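# When Types Count and Closures Get Large

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of computing downward closures of higher-order word languages. These closures have been known to be computable since 2016, but no complexity bound was available beyond order two. We show that no primitive recursive bound exists: already at order six, the smallest automaton for the closure can have Ackermannian size. We also prove an Ackermannian upper bound for all orders. Inclusion and equality of downward closures are therefore ACKERMANN-complete, and the same results hold for upward closures. The lower bound uses behavioral intersection types, and the upper bound uses a finite refinement property.

## 1 Introduction

The *downward closure* ${\downarrow}L$ of a language $L$ consists of the scattered subwords of its members. By Higman's lemma [6] it is always regular, which makes it a useful finite-state abstraction of an infinite-state program. Zetzsche [16] showed how to compute it for indexed languages. Hague, Kochems and Ong [5] extended this to higher-order pushdown automata, and Clemente, Parys, Salvati and Walukiewicz [4] to all *higher-order grammars*, the model underlying higher-order model checking.

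These algorithms search for a description of the closure without bounding its size. For indexed languages, that is, at order two, Mandel, Mascle and Zetzsche [9] recently proved that triply exponential automata are necessary and sufficient. One might expect a few more exponentials for each further order, as happens for emptiness. To our knowledge, it has been open whether even a primitive recursive bound exists.

We settle this question, and present the lower bound using types like those that Catozi, Dal Lago and Sekiyama [3] developed for effect handlers. They refine simple types by *behavioral intersection types*, which record the operations a computation performs and the set of ways its continuation is resumed. They then explain decidability and undecidability by whether a simple type has finitely many refinements. Both cases arise for higher-order grammars. Finitely many refinements suffice to answer any one question about the closure. However, a simple type has unboundedly many refinements overall, and the closure can distinguish them.

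Let $F_0(n)=n+1$ and $F_{j+1}(n)=F_j^{\,n+1}(n)$, and write ${\uparrow}L$ for the upward closure of $L$.

**Theorem 1.1.**

1. For all $k\ge1$ and $n\ge0$ there is a grammar $G$ of order six and size $O(k^2+n)$, over $2k+2$ letters, such that every nondeterministic finite automaton (NFA) for ${\downarrow}L(G)$ or ${\uparrow}L(G)$ has more than $F_k(n)-n$ states.
2. There is a constant $c$ such that, for every grammar $G$ of any order over $\Sigma$, NFAs for both closures can be computed in time $F_{|\Sigma|+c}(|G|+2)$.
3. Inclusion and equality of downward closures, and of upward closures, are ACKERMANN-complete. Hardness holds at order six.

The paper makes three contributions.

- A counter that a grammar cannot keep correct, but whose errors always show in the generated word. This is in Section 4.
- A nesting of these counters that is robust under taking subwords and superwords. This gives the lower bounds, in Section 5.
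- A quantitative form of the order reduction of [4], from which the upper bound follows. This is in Sections 6 and 7.

## 2 A High-Level View

To compute $F_{j+1}(n)$, a program must apply $F_j$ exactly $n+1$ times. A simply typed program can iterate with a Church numeral, but the numeral driving the loop has a larger type than the data passing through it. The result of one iteration therefore cannot drive the next, and this keeps such computations elementary at each order.

We let the loop run for an arbitrary number of rounds, and make it produce evidence of how many there were. The loop holds $n+1$ distinct names, distributed between two sets $T$ and $D$. In each round it rebuilds both sets using exactly $n+1$ nondeterministic picks. One pick moves a name from $T$ to $D$, and the other $n$ keep a name where it was. A numeral can enforce the number of picks, because only sets pass through this inner iteration.

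Nothing prevents a name from being picked twice. In that case another name is lost forever. At the end, the loop prints $n+1$ names from $D$. If these are all different, then no name was lost and there were exactly $n+1$ rounds.

A set is implemented as a term that resumes its continuation with any one of its members, much as a handler for a choice operation does. Its simple type does not depend on the set, but its behavioral type *is* the set. The argument above thus takes place entirely at the level of types.

All names have the same length, so the printed lists form an antichain for the subword order. A run that miscounts may print a very long word, but it cannot reproduce the correct list. The word printed by the correct run is consequently a maximal word of the language.

## 3 Grammars and Their Closures

**Terms.** Simple types are built from $o$ and $\to$, with $\mathrm{ord}(o)=0$ and $\mathrm{ord}(\theta\to\theta')=\max(\mathrm{ord}(\theta)+1,\mathrm{ord}(\theta'))$. Terms of type $o$ are *ground*. A *grammar* has letters of type $o\to o$, an end marker $\mathsf e:o$, simply typed nonterminals, a ground start symbol, and finitely many rules $A\,\vec x\to M$ with $M$ a ground applicative term. Its order is the largest order of a nonterminal. Its size $|G|$ includes its alphabet and types. Safety is not required.

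An abstraction $\lambda\vec y.M$ in a rule, with $M$ ground, abbreviates a fresh nonterminal applied to the free variables of the abstraction.

**Operational semantics.** For a word $u=a_1\cdots a_m$, let $u(M)=a_1(\cdots(a_mM))$. A rule $A\,\vec x\to M$ rewrites $u(A\,\vec N)$ to $u(M[\vec N/\vec x])$. A *derivation* is a rewriting sequence ending in some $w(\mathsf e)$. The language $L(G)$ consists of the words $w$ derived from the start symbol.

**Subwords.** We write $u\sqsubseteq v$ when $u$ is obtained from $v$ by deleting letters. Words are *comparable* when one is a subword of the other. Comparable words of equal length are equal. If a letter occurs equally often in $u$ and $v$, an embedding of $u$ into $v$ must match its occurrences in order, and so it embeds the intervening factors pairwise.

**Complexity.** ACKERMANN is the class of problems decidable in time $F_{p(n)}(p(n))$ for some primitive recursive $p$. Hardness refers to primitive recursive many-one reductions [12]. The value $F_j(n)$ is monotone in both $j$ and $n$, and every primitive recursive function is bounded by some $F_c$ on arguments at least two.

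## 4 Behavioral Intersection Typing for Counters

### 4.1 Behaviors

A *behavior* $B$ is a set of pairs $(u,\tau)$, where $u$ is a word and $\tau$ is a tuple of the refinement types defined below. It describes a computation that prints $u$ and then resumes a continuation with arguments of types $\tau$. We omit $u$ or $\tau$ when it is empty.

**Definition 4.1.** For closed terms $M$ and $\kappa$ with $M$ ground, we write $M\triangleright\kappa:B$ if both of the following hold.

- **(R)** Every derivation from $M$ passes through some $u(\kappa\,\vec V)$ with $\vec V:\tau$ and $(u,\tau)\in B$.
- **(E)** For every $(u,\tau)\in B$, there is $\vec V:\tau$ with $M\to^*u(\kappa\,\vec V)$.

These conditions play the roles of subject reduction and subject expansion. The next lemma corresponds to leaf replacement in [3].

**Lemma 4.2 (Composition).**

1. If $M$ has a nonterminal at its head, and its one-step reducts $M_i$ satisfy $M_i\triangleright\kappa:B_i$, then $M\triangleright\kappa:\bigcup_iB_i$.
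2. Suppose $M\triangleright\kappa:B$, and $\kappa\,\vec V\triangleright\kappa':B_\tau$ whenever $\vec V:\tau$ and $\tau$ occurs in $B$. Then
$$M\triangleright\kappa':\{(uu',\tau')\mid(u,\tau)\in B,\ (u',\tau')\in B_\tau\}.$$

*Proof.* For (R), cut the derivation after its first step in (1), or at $u(\kappa\,\vec V)$ in (2), and apply the hypothesis to the remainder. For (E), concatenate the rewriting sequences. ∎

### 4.2 Sets and Numbers

We use the following simple types, of orders 1, 3, 4 and 5.

```
Name    = o → o
Set     = (Name → o) → o
Printer = Set → o → o
Keeper  = Set → Set → Set → Set → (Set → Set → o) → o
```

Below, $U,T,D,T',D'$ are finite sets of words over $\{\mathsf a,\mathsf b\}$. Let $K_n(T,D,T',D')$ be the set of pairs obtainable from $(T',D')$ in exactly $n$ steps. Each step either adds a member of $T$ to the first component or adds a member of $D$ to the second. The word added may already be present.

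The refinement types are defined as follows, where $M$ and $\kappa$ range over all closed terms of the appropriate simple types.

- A name $x$ has type $u$ if $x\,M\triangleright M:\{u\}$.
- A set $s$ has type $U$ if $s\,\kappa\triangleright\kappa:\{(\varepsilon,u)\mid u\in U\}$.
- A printer $p$ has type $\mathit{print}_n$ if $p\,s\,M\triangleright M:U^{n+1}$ whenever $s:U$.
- A keeper $r$ has type $\mathit{keep}_n$ if $r\,\vec s\,\kappa\triangleright\kappa:K_n(T,D,T',D')$ whenever $\vec s:(T,D,T',D')$.

Let $\mathcal N_n=\{\mathsf a^i\mathsf b^{n-i}\mid0\le i\le n\}$, a set of $n+1$ words of length $n$. A triple $(r,p,s)$ *has type* $n$ if its components have types $\mathit{keep}_n$, $\mathit{print}_n$ and $\mathcal N_n$.

Consider the following rules. The nonterminal `Empty`, of type `Set`, has no rule.

```
Id y                → y
One x κ             → κ x
Or s s' κ           → s κ  |  s' κ
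Names s κ           → s (λx. κ (λy. a (x y)))
                    | s (λx. κ (λy. x (b y)))
Print0 s y          → s (λx. x y)
Print p s y         → s (λx. x (p s y))
Keep0 t d t' d' κ   → κ t' d'
Keep r t d t' d' κ  → t (λx. r t d (Or t' (One x)) d' κ)
                    | d (λx. r t d t' (Or d' (One x)) κ)
Move r t d κ        → t (λx. r t d Empty (One x) κ)
```

Write $(T,D)\rightsquigarrow_n(T',D')$ when $(T',D')\in K_n(T,D,\emptyset,\{u\})$ for some $u\in T$.

**Lemma 4.3 (Typing).**

1. The triple $(\mathtt{Keep0},\mathtt{Print0},\mathtt{One\ Id})$ has type $0$.
2. If $(r,p,s):n$, then $(\mathtt{Keep}\ r,\mathtt{Print}\ p,\mathtt{Names}\ s):n+1$.
3. If $r:\mathit{keep}_n$, $t:T$ and $d:D$, then
$$\mathtt{Move}\ r\ t\ d\ \kappa\triangleright\kappa:\{(T',D')\mid(T,D)\rightsquigarrow_n(T',D')\}.$$

*Proof.* Each case applies Lemma 4.2 to the displayed rules. `Empty` has type $\emptyset$, `One` sends type $u$ to $\{u\}$, and `Or` takes unions. If $x:u$, the two names constructed by `Names` have types $\mathsf au$ and $u\mathsf b$, and $\mathsf a\mathcal N_n\cup\mathcal N_n\mathsf b=\mathcal N_{n+1}$. Each printing rule prints one member of its set. `Keep` performs the first step in the definition of $K_{n+1}$ and leaves the other $n$ to $r$. Finally, `Move` picks $u\in T$ and calls $r$ on $(T,D,\emptyset,\{u\})$. ∎

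### 4.3 Conservation

Call $(T,D)$ a *partition* if $T\cup D=\mathcal N_n$ and $T\cap D=\emptyset$. An *exact move* replaces a partition by $(T\setminus\{u\},D\cup\{u\})$ for some $u\in T$.

**Lemma 4.4 (Conservation).** Every exact move is a $\rightsquigarrow_n$-step. Every step $(T,D)\rightsquigarrow_n(T',D')$ satisfies $T'\cup D'\subseteq T\cup D$. If moreover $(T,D)$ is a partition and $T'\cup D'=\mathcal N_n$, then the step is an exact move.

*Proof.* An exact move picks $u$ and then each of the other $n$ names once. The inclusion holds because every pick comes from $T\cup D$.

If $T'\cup D'=\mathcal N_n$, the $n+1$ picks must be distinct. Hence $T'\subseteq T\setminus\{u\}$ and $D'\subseteq D\cup\{u\}$, where $u$ is the first pick. The right-hand sides partition $\mathcal N_n$ and the left-hand sides cover it, so both inclusions are equalities. ∎

## 5 Large Closures

### 5.1 Nesting the Counters

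Fix $k\ge1$, and add letters $\mathsf c_j,\mathsf s_j$ for $1\le j\le k$. Let $\nu$ abbreviate the parameters $r\,p\,s$. Let $\gamma_k$ be the empty parameter list, and put $\gamma_{j-1}=\gamma_j\,r_j\,p_j\,t_j\,d_j$. The list $\gamma_j$ holds the counters of the loops above level $j$.

The grammar $G_{k,n}$ extends the rules of Section 4.2 as follows. Here $1\le j\le k$, and $\nu_n$ is the triple of type $n$ given by Lemma 4.3.

$$
\begin{aligned}
\mathtt{Start}&\to\mathtt{Call}_k\ \nu_n\\
\mathtt{Call}_0\ \gamma_0\ r\,p\,s&\to\mathtt{Ret}_0\ \gamma_0\ (\mathtt{Keep}\ r)\,(\mathtt{Print}\ p)\,(\mathtt{Names}\ s)\\
\mathtt{Call}_j\ \gamma_j\ r\,p\,s&\to\mathtt{Loop}_j\ \gamma_j\ r\,p\,s\ \mathtt{Empty}\ r\,p\,s\\
\mathtt{Loop}_j\ \gamma_{j-1}\ \nu&\to\mathtt{Move}\ r_j\,t_j\,d_j\ (\lambda t\,d.\ \mathtt{Call}_{j-1}\ \gamma_j\ r_j\,p_j\,t\,d\ \nu)\\
\mathtt{Loop}_j\ \gamma_{j-1}\ \nu&\to\mathsf c_j\,(p_j\,d_j\,(\mathtt{Ret}_j\ \gamma_j\ \nu))\\
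\mathtt{Ret}_{j-1}\ \gamma_{j-1}\ \nu&\to\mathsf s_j\,(\mathtt{Loop}_j\ \gamma_{j-1}\ \nu)\\
\mathtt{Ret}_k\ \nu&\to\mathsf e
\end{aligned}
$$

Every parameter has order at most five, including those of the abbreviated nonterminals. The grammar therefore has order six. Its size is $O(k^2+n)$.

We define behaviors $O_j(n)$ by induction on $j$. Put $O_0(n)=\{(\varepsilon,n+1)\}$. For $j\ge1$, let $O_j(n)$ consist of all pairs
$$(u_1\mathsf s_j\cdots u_m\mathsf s_j\,\mathsf c_j\,z,\ n_m),\qquad m\ge0,$$
such that:

- $n_0=n$ and $(u_i,n_i)\in O_{j-1}(n_{i-1})$ for $1\le i\le m$;
- $z\in D^{n+1}$ for some $(T,D)$ reachable from $(\mathcal N_n,\emptyset)$ in exactly $m$ steps of $\rightsquigarrow_n$.

**Lemma 5.1.** If $\nu:n$, then $\mathtt{Call}_j\,\gamma\,\nu\triangleright\mathtt{Ret}_j\,\gamma:O_j(n)$ for all closed arguments $\gamma$.

*Proof.* We use induction on $j$. The case $j=0$ is Lemma 4.3(2).

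For $j\ge1$, the call enters $\mathtt{Loop}_j$ with $r_j:\mathit{keep}_n$ and $p_j:\mathit{print}_n$, and these arguments never change. Initially the sets have types $(\mathcal N_n,\emptyset)$ and the current number has type $n$.

Suppose the loop is entered with types $(T,D)$ and $n'$. By Lemma 4.3(3) and the induction hypothesis, its first rule performs a step $(T,D)\rightsquigarrow_n(T',D')$ and prints $u\mathsf s_j$ for some $(u,n'')\in O_{j-1}(n')$. It then re-enters the loop with types $(T',D')$ and $n''$. All these choices can be realized. The second rule prints any word of $\mathsf c_jD^{n+1}$ and returns the current number.

Condition (R) follows by induction on the length of the derivation, and (E) by induction on $m$. ∎

In particular, $L(G_{k,n})$ is the set of words occurring in $O_k(n)$.

### 5.2 An Isolated Word

Let $z_n$ list all members of $\mathcal N_n$ in a fixed order. Define $w_0(n)=\varepsilon$ and
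$$w_j(n)=\Bigl(\prod_{i=0}^{n}w_{j-1}\bigl(F_{j-1}^{\,i}(n)\bigr)\,\mathsf s_j\Bigr)\,\mathsf c_j\,z_n.$$

**Lemma 5.2 (Isolation).** The pair $(w_j(n),F_j(n))$ belongs to $O_j(n)$. It is the only pair in $O_j(n)$ whose word is comparable to $w_j(n)$.

*Proof.* We use induction on $j$, the case $j=0$ being immediate. For membership, perform $n+1$ exact moves and print $z_n$.

For uniqueness, take a pair as in the definition of $O_j(n)$ whose word is comparable to $w_j(n)$. Neither $\mathsf c_j$ nor $\mathsf s_j$ occurs in a word of $O_{j-1}$. Thus $\mathsf c_j$ occurs exactly once in each of the two words, and $z$ is comparable to $z_n$. Both have length $n(n+1)$, so $z=z_n$.

It follows that $D=\mathcal N_n$. For $n\ge1$, cut $z$ into blocks of length $n$. For $n=0$, use that $D$ is nonempty. By Lemma 4.4, no name was lost and all $m$ steps were exact moves. Hence $m=|D|=n+1$.

The two words now contain equally many letters $\mathsf s_j$, so each $u_i$ is comparable to $w_{j-1}(F_{j-1}^{\,i-1}(n))$. We proceed from left to right, starting from $n_0=n$. Once $n_{i-1}=F_{j-1}^{\,i-1}(n)$ is known, the induction hypothesis gives $u_i=w_{j-1}(n_{i-1})$ and $n_i=F_{j-1}^{\,i}(n)$. The pair is therefore $(w_j(n),F_j(n))$. ∎

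*Proof of Theorem 1.1(1).* By induction on $k$, the word $w=w_k(n)$ contains $F_k(n)-n$ letters $\mathsf s_1$. By Lemma 5.2, $w$ is maximal in ${\downarrow}L(G_{k,n})$ and minimal in ${\uparrow}L(G_{k,n})$. In an NFA with at most $|w|$ states, an accepting run on $w$ contains a cycle reading a nonempty factor. Repeating that cycle contradicts maximality, and removing it contradicts minimality. ∎

### 5.3 Hardness

**Proposition 5.3.** Inclusion and equality of downward closures, and of upward closures, are ACKERMANN-hard at order six.

*Proof.* Fix a problem in ACKERMANN. The usual simulation of Turing machines by counter machines uses counter values exponential in the space. From an instance we can therefore compute, primitive recursively, a number $k\ge1$ and a deterministic counter machine $\mathcal M$ with the following property. Started with zero counters, $\mathcal M$ halts with the correct answer, and its counters never exceed $F_k(k)$.

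Let $\mathcal M$ have $h$ counters. Add to $G_{k,k}$ a letter $\#$, a nonterminal $\mathtt{Done}$, and a nonterminal $Q_q$ for each instruction $q$. These nonterminals have parameters $r,p,t_1,d_1,\dots,t_h,d_h$. Below, brackets indicate the parameters that change.

- If $q$ increments counter $i$ and goes to $q'$, its right-hand sides are
$$\mathtt{Move}\ r\,t_i\,d_i\,(\lambda t\,d.\,Q_{q'}[t_i:=t,\,d_i:=d])\quad\text{and}\quad\mathtt{Done}[t_i:=\mathtt{Empty}].$$
- If $q$ goes to $q'$ when counter $i$ is zero, and otherwise decrements it and goes to $q''$, they are
$$Q_{q'}[d_i:=\mathtt{Empty}]\quad\text{and}\quad\mathtt{Move}\ r\,d_i\,t_i\,(\lambda d\,t.\,Q_{q''}[t_i:=t,\,d_i:=d]).$$
- The accepting instruction calls $\mathtt{Done}$, and the rejecting instruction has no rule.
- $\mathtt{Done}$ rewrites to $p\,(\mathtt{Or}\ t_1\,d_1)\,(\cdots(p\,(\mathtt{Or}\ t_h\,d_h)\,\mathsf e))$.

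We obtain a grammar $H'$ by changing $\mathtt{Ret}_k\ r\,p\,s$ so that it prints $\#$ and calls the initial instruction, with every $t_i=s$ and $d_i=\mathtt{Empty}$. The grammar $H$ is the same, except that it calls $\mathtt{Done}$ directly. Both have order six. By Lemmas 4.3, 4.4 and 5.1,
$$L(H')\subseteq L(H)=\{u\#z\mid(u,n)\in O_k(k),\ z\in\mathcal N_n^{\,h(n+1)}\}.$$

Consider a run of the instruction rules that loses no name from any pair $(T_i,D_i)$. By Lemma 4.4, its moves are exact, and each set it discards is empty. It therefore follows $\mathcal M$, with counter values $|D_i|$. It reaches $\mathtt{Done}$ only on acceptance, or when a counter of value $n+1$ is about to be incremented. Conversely, $\mathcal M$ can be followed without loss up to either event.

If $\mathcal M$ accepts, then for every $n$ there is a lossless run to $\mathtt{Done}$. Hence $L(H')=L(H)$.

Suppose that $\mathcal M$ rejects. Put $n=F_k(k)$ and $w=w_k(k)\,\#\,z_n^h\in L(H)$. Consider a derivation in $H'$ of a word comparable to $w$. By Lemma 5.2, it prints $w_k(k)$ before $\#$ and computes the number $n$. Its suffix has the same length as $z_n^h$, so it equals $z_n^h$. The derivation thus reaches $\mathtt{Done}$ without loss, which is impossible. Hence $w$ belongs to neither closure of $L(H')$. ∎

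## 6 Finite Refinements and Thresholds

For the upper bound, we need a threshold beyond which large letter counts imply unbounded ones. We follow the order reduction of [4], and give a proof that exposes the bound.

### 6.1 Counting Programs

Fix $\delta\ge1$. Let $\mathbb K$ be the semiring of subsets of $\mathbb N^\delta$, with union as $\vee$ and elementwise addition as product. Thus $0=\emptyset$ and $1=\{\vec0\}$. Let $\iota_i$ add the $i$th unit vector to every member of a set.

A *counting program* $C$ consists of simply typed equations $A\,\vec x=M$ and a ground start symbol. Each $M$ is a ground applicative term, which may use $0$, $1$ and the fully applied operations $\vee$, $\cdot$ and $\iota_i$. Its semantics $[\![-]\!]$ is the least fixed point in continuous functions over $\mathbb K$. We include $\delta$ in its size and define
$$\mathrm{val}(C)=\sup\{\min\nolimits_i x_i\mid x\in[\![\mathtt{Start}]\!]\},\qquad\sup\emptyset=0.$$

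**Proposition 6.1 (Lowering).** From $C$ of order $n\ge1$, one can primitive recursively construct $C'$ of order at most $n-1$ such that
$$\log_2(1+\mathrm{val}(C))\le\mathrm{val}(C')\le\mathrm{val}(C).$$

The proof occupies the next two subsections.

### 6.2 The Translation

First give every nonterminal an extra ground parameter $z$, passed unchanged, and replace $1$ by $z$. The start term becomes $\mathtt{Start}\,\star$, where $\star$ denotes $1$. This preserves the value and the order.

The *support* of a vector $x$ is $(\min(1,x_i))_i$. We also interpret the program in monotone functions over the finite semiring of sets of supports, whose product takes coordinatewise maxima. Write $\widehat M$ for the resulting *abstract value* of $M$, given abstract values for its variables. For closed ground $M$, this is the set of supports of the vectors in $[\![M]\!]$. Indeed, every finite unfolding normalizes to a semiring expression, and taking supports is a homomorphism that preserves unions.

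We use $1,\dots,\delta$ as *markers*, each following one path through the computation. A *refinement* of $\theta_1\to\cdots\to\theta_m\to o$ has the form
$$\tau=(v_1,\sigma_1)\to\cdots\to(v_m,\sigma_m)\to S.$$
Here $S$ is a nonempty set of markers, $v_l$ is an abstract value of type $\theta_l$, and $\sigma_l$ is a set of refinements of $\theta_l$. The sets $\mathrm{own}(\rho)$, indexed by the pairs $(l,\rho)$ with $\rho\in\sigma_l$, must be pairwise disjoint subsets of $S$. We define $\mathrm{own}(\tau)$ as $S$ minus their union, and call $\tau$ *marked* if this set is nonempty.

This system has the finite refinement property: each simple type has finitely many refinements, and they can be listed primitive recursively.

We translate a term $M$ at a refinement $\tau$ to a term $M_\tau$. This term takes one argument for each $\rho\in\sigma_l$ with $\theta_l\ne o$, and returns a ground value. Ground arguments disappear, so every positive order decreases. A variable $x$ becomes a family of *components* $x_\rho$, and $\star_S=1$. The other clauses are
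$$
\begin{aligned}
(M\,N)_\tau&=\bigvee\nolimits_\sigma M_{(\widehat N,\sigma)\to\tau}\bullet(N_\rho)_{\rho\in\sigma},\\
(M\cdot N)_S&=\bigvee\nolimits_{S=S_1\uplus S_2}M_{S_1}\cdot N_{S_2},\\
(M\vee N)_S&=M_S\vee N_S,\qquad(\iota_iM)_S=\iota_iM_S,\qquad0_S=0.
\end{aligned}
$$
In the first clause, $\sigma$ ranges over the choices that give a refinement. The operation $\bullet$ is application if $N$ is not ground, and pointwise multiplication by $\prod_\rho N_\rho$ if it is. In the second clause, $M_\emptyset$ means the constant $\widehat M$, read as a finite subset of $\mathbb N^\delta$.

For a nonterminal with equation $A\,\vec x=M$, put $A_\tau=0$ if $\tau$ is marked. Otherwise define $A_\tau$ by $M_S$, using the abstract values $v_l$ listed in $\tau$. In this definition, the component $(x_l)_\rho$ is:

- $0$, if $\rho\notin\sigma_l$;
- $1$, if $\rho\in\sigma_l$ and $x_l$ is ground;
- a formal parameter, otherwise.

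The program $C'$ starts with $(\mathtt{Start}\,\star)_{\{1,\dots,\delta\}}$. To put it in applicative form, move joins and scalar factors out of function position and $\eta$-expand arguments. Both the resulting abstractions and their free variables have order at most $n-2$. Naming them by fresh nonterminals keeps the order at most $n-1$. For $n=1$, no parameters or abstractions remain.

### 6.3 Correctness

Call a map *linear* if it preserves all joins and commutes with multiplication by elements of $\mathbb K$. Call a value *admissible* at $\tau$ if, on admissible arguments, it is linear in each marked argument. Ground values are always admissible. Admissibility is preserved by joins, by scalar multiplication and by application to admissible values.

**Lemma 6.2 (Linearity).** Assume that nonterminals and components have admissible values. Then $[\![M_\tau]\!]$, as a function of the components, is a finite join of admissible-valued functions $f$. Each $f$ has an associated set $X$ of marked components such that:

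- the owned sets of the members of $X$ partition $\mathrm{own}(\tau)$;
- $f$ is linear in each member of $X$, and does not depend on any other marked component.

*Proof.* We use induction on $M$, treating $\star$ as a variable. The claim is immediate for variables. It holds for nonterminals because their marked translations are zero.

For an application, $\mathrm{own}(\tau)$ is the disjoint union of $\mathrm{own}((\widehat N,\sigma)\to\tau)$ and the sets $\mathrm{own}(\rho)$ for $\rho\in\sigma$. By induction, the unmarked arguments depend on no marked component. The operation $\bullet$ is linear in the function and in each marked argument, so their joins distribute. In each resulting summand the associated sets are disjoint, and we take their union as $X$.

Products are handled in the same way. The remaining operations are immediate. ∎

Now let $\tau$ be an unmarked refinement of a nonterminal $A$. The marked components listed in $\tau$ have owned sets that partition $S$. In the definition of $A_\tau$, a summand vanishes unless its set $X$ is contained in this list, and then $X$ is the whole list. So the definition is linear in every marked component listed. By induction, all fixed-point iterates are admissible, and so is their limit.

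**Lemma 6.3 (Subject Reduction and Expansion).** If $A\,\vec x=M$ and the terms $\vec N$ are closed, then
$$[\![(A\,\vec N)_S]\!]=[\![(M[\vec N/\vec x])_S]\!].$$

*Proof.* By compositionality, the right-hand side is $M_S$ evaluated at $(x_l)_\rho=[\![(N_l)_\rho]\!]$, with abstract values $\widehat N_l$.

The left-hand side is a join over unmarked refinements $\tau$ of $A$. By linearity, evaluating a ground component at $1$ and then multiplying by $(N_l)_\rho$ amounts to evaluating it at $(N_l)_\rho$. Thus the summand for $\tau$ is the right-hand side with the components not listed in $\tau$ set to zero. This gives one inclusion.

For the other, take a summand $f$ from Lemma 6.2, with associated set $X$. Listing $X$ and all unmarked components gives an unmarked refinement of $A$ whose summand contains $f$. ∎

*Proof of Proposition 6.1.* For closed ground $M$ and every marker set $S$, possibly empty, we claim:

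- **(a)** Every vector of $[\![M_S]\!]$ is below some vector of $[\![M]\!]$.
- **(b)** For every $x\in[\![M]\!]$ there is $y\in[\![M_S]\!]$ with $y_i\ge\min(1,x_i)$ for all $i$, and $y_i\ge\log_2(1+x_i)$ for $i\in S$.

For $S=\emptyset$, both follow from the description of $\widehat M$.

For the other cases, continuity lets us work with finite iterates. Give each nonterminal occurrence an index that decreases on unfolding, with index zero denoting $0$. Abstract values, and the upper bound in (a), continue to refer to the unindexed program. Lemma 6.3 holds for positive indices by the same proof. Unfolding now terminates, by strong normalization, so we can argue by induction on head unfolding and passage to operands.

Lemma 6.3 handles unfolding. For (a), the remaining cases are immediate. For (b), only products need comment. Write $x=x'+x''$, and give each marker $i\in S$ to a factor with the larger $i$th coordinate, say $x'_i\ge x''_i$. If $x''_i=0$, the induction hypothesis suffices. Otherwise the factors together contribute at least
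$$\log_2(1+x'_i)+1\ge\log_2(1+x_i).$$

Applying (a) and (b) to the start term with all markers gives the two inequalities. ∎

**Corollary 6.4 (Threshold).** If $\mathrm{val}(C)$ is finite, it is bounded by a primitive recursive function of $|C|$.

*Proof.* At order zero, the program generates derivation trees labeled by its subterms. Suppose a tree has at least $2^{|C|+2}$ occurrences of every $\iota_i$.

Fix $i$, and always descend to a child containing the most occurrences of $\iota_i$. A count $x$ drops to at least $(x-1)/2$ at each step, so it drops strictly more than $|C|$ times. Two drops occur at nodes with the same label, and the context between them contains $\iota_i$. Inserting copies of these contexts, for all $i$, makes all coordinates arbitrarily large.

Thus a finite value at order zero is less than $2^{|C|+2}$. The general case follows by applying Proposition 6.1 at most $|C|$ times. ∎

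## 7 Back to Closures

A *pattern* $P$ is a product of $|P|$ atoms, each a letter or a star $\Gamma^*$ with $\emptyset\ne\Gamma\subseteq\Sigma$. We identify a pattern with its language.

**Lemma 7.1 (Short Witnesses).** There is a monotone primitive recursive function $b$ such that, for $x=|G|+|P|+1$:

1. if $P\cap L(G)$ is nonempty, it contains a word of length at most $b(x)$;
2. if $P\setminus{\downarrow}L(G)$ is nonempty, it contains a word of length at most $b(x)$.

Both nonemptiness conditions are decidable in primitive recursive time.

*Proof.* Part (1) is the usual finite-model argument (cf. [7]), and works for any NFA. Interpret $o$ as the powerset of its states. The fixed-point iteration for $G$ stabilizes after primitive recursively many steps, which decides whether the intersection is empty. If it is not, a word in it comes from the corresponding finite unfolding of $G$. This unfolding is a simply typed term with constants for choice and failure, and the size of its normal form has a primitive recursive bound [14].

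For (2), we may assume that $P$ has stars $\Gamma_1^*,\dots,\Gamma_\delta^*$ with $\delta\ge1$. Let $P[\vec h]$ be the word that replaces the $i$th star by $h_i$ copies of a fixed listing of $\Gamma_i$. Then $P\subseteq{\downarrow}L(G)$ if and only if $P[h,\dots,h]\in{\downarrow}L(G)$ for all $h$.

Take an NFA that guesses a subword $P[\vec h]$ of its input and emits $\iota_i$ after each listing of $\Gamma_i$. Form its product with $G$ by replacing each term by a family indexed by states, with $(M\,N)^q=M^q\,(N^{q'})_{q'}$. Letters follow the transitions, alternative rules are joined, and $\mathsf e^q$ is $1$ or $0$ according to whether $q$ is final. The resulting counting program denotes $\{\vec h\mid P[\vec h]\in{\downarrow}L(G)\}$.

If $P\not\subseteq{\downarrow}L(G)$, this program has finite value. Corollary 6.4 then bounds an $h$ with $P[h,\dots,h]\notin{\downarrow}L(G)$. To decide the condition, test each candidate witness $v$ by intersecting $L(G)$ with the regular language ${\uparrow}\{v\}$. ∎

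**Lemma 7.2 (Splitting).** Suppose $u,v\in P$ and $v\not\sqsubseteq u$. Then $u$ belongs to a pattern obtained from $P$ by replacing one star $\Gamma^*$ by at most $2|v|$ atoms, whose stars are over proper subsets of $\Gamma$.

*Proof.* Factor both words according to $P$. For some atom, necessarily a star $\Gamma^*$, the factor $a_1\cdots a_h$ of $v$ does not embed into the corresponding factor of $u$. Greedy matching places the latter in
$$(\Gamma\setminus\{a_1\})^*a_1\cdots(\Gamma\setminus\{a_{f-1}\})^*a_{f-1}(\Gamma\setminus\{a_f\})^*$$
for some $f\le h$. Stars over the empty alphabet are omitted. ∎

*Proof of Theorem 1.1(2).* Fix $u\in L(G)$ and start with $P=\Sigma^*$. While $P\not\subseteq{\downarrow}L(G)$, take a witness $v$ from Lemma 7.1(2). Since $v\not\sqsubseteq u$, we can apply Lemma 7.2. Call $|\Gamma|$ the *rank* of this step.

The process terminates, because the numbers of stars of each alphabet size, listed from the largest size down, decrease lexicographically. Each step increases $x=|G|+|P|+1$ to at most $g_0(x)=x+2b(x)$. Put $g_{r+1}(x)=g_r^{\,x+1}(x)$.

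We claim that a sequence of steps, all but possibly the last of rank at most $r$, increases $x$ to at most $g_r(x)$. For $r=0$ there is at most one step. For $r+1$, no star of size $r+1$ is created before the last step, so at most $x$ earlier steps have that rank. Cutting after each of them gives at most $x+1$ sequences to which the induction hypothesis applies.

Choose $c$ with $g_0\le F_c$ on arguments at least two. Then $g_r\le F_{c+r}$ on those arguments. Every $u\in L(G)$ therefore lies in a pattern contained in ${\downarrow}L(G)$ with at most $N=F_{|\Sigma|+c}(|G|+2)$ atoms. To compute ${\downarrow}L(G)$, enumerate the patterns of that size, test their inclusion by Lemma 7.1, and take the union of the downward closures of those that pass.

For the upward closure, let $u$ be a minimal word of $L(G)$, and run the same process with witnesses $v\in P\cap L(G)$. Either $v=u$, and we stop, or $v\not\sqsubseteq u$ by minimality. Thus $|u|\le b(N)$, and it suffices to enumerate the words of $L(G)$ up to that length.

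Both computations take time primitive recursive in $N$, which is absorbed by increasing $c$. ∎

Comparing the computed NFAs places inclusion and equality in ACKERMANN. Together with Proposition 5.3, this proves Theorem 1.1(3).

## 8 Related Work

### 8.1 Subword Closures

The effective study of both closures goes back to van Leeuwen [15]. The reduction of downward closures to simultaneous unboundedness, used in Lemma 7.1, is due to Zetzsche [16]. He also proved lower bounds that grow with the order but are elementary at each order [17]. Parys [10] showed that simultaneous unboundedness itself is elementary at each order. Theorem 1.1 therefore separates the cost of that test from the cost of computing the closure. The elementary bound of [9] covers all grammars of order two, since safety is no restriction there [1].

### 8.2 Intersection Types

Definition 4.1 and Lemma 4.2 adapt the behavioral types of [3], which does not consider subword closures. Finite refinement as a decision method is due to Kobayashi [7].

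The two ideas behind Section 6, following boundedly many paths and then removing ground arguments, come from [4]. See also [2] for removing ground arguments, and [11] for annotating programs with finite-model values. Our addition there is the explicit threshold.

### 8.3 Unreliable Simulations

Checking a conserved budget at the end of a lossy computation is a standard technique in Ackermann-hardness proofs [13]. The ranking argument of Section 7 resembles the analysis of decomposition algorithms in [8].

A recent preprint [18] announces that unsafe grammars generate languages that are not context-sensitive. That statement prompted us to look for simulations certified by their output. We use none of its results and have not compared the constructions, so its gadgets may overlap with those of Section 4.

## 9 Conclusion

Computing the subword closures of higher-order languages has Ackermannian complexity. From order six onward, the level reached in the fast-growing hierarchy is governed by the size of the alphabet. For every fixed alphabet the closures are primitive recursively computable, even when the order is unbounded.

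The exact complexity remains open at orders three to five, and for safe grammars of fixed order above two. Our lower bound does not apply to safe grammars, because the term $\mathtt{One}\ x$ has order three and captures a variable of order one.
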